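\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\imp}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Large solutions of the Vlasov--Poisson system]{Bounded velocities, global
existence and scattering for large solutions of the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Vlasov--Poisson system with large, compactly supported data and no
symmetry. In three dimensions we prove that the velocities in a plasma remain
bounded for all time and that its density decays uniformly. In four dimensions we
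prove global existence and scattering, for all data in the repulsive case and below
the sharp threshold in the attractive case. Both proofs rest on an $N$-particle
interaction Morawetz inequality with $N\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem for the Vlasov--Poisson system
\begin{equation}\label{vp}
\begin{cases}
\partial_t f+v\cdot\nabla_x f+\kappa E\cdot\nabla_v f=0,\qquad f(0)=f_0,\\
E=K*\rho,\qquad K(x)=x/|x|^{d},\qquad \rho=\int f\,dv,
\end{cases}
\end{equation}
where $x,v\in\R^d$ and $d\in\{3,4\}$. The force is repulsive for $\kappa=1$ and
attractive for $\kappa=-1$. We always assume that $0\le f_0\in C^1_c(\R^{2d})$.
There is a unique maximal $C^1$ solution whose support is bounded on compact time
intervals, and it can be continued as long as its velocity support stays bounded;
see \cite{Horst}.

The flow preserves the norms $\|f(t)\|_p$, $1\le p\le\infty$, and the energy
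$$
\mathcal H=\frac12\iint|v|^2f\,dx\,dv
+\frac{\kappa}{2(d-2)}\iint\frac{\rho(x)\rho(y)}{|x-y|^{d-2}}\,dx\,dy .
$$
For $d=3$, solutions are global by the work of Pfaffelmoser \cite{Pf}, Lions and
Perthame \cite{LP}, and Schaeffer \cite{Sch}. A repulsive solution is expected to
disperse, and in particular its velocities should remain bounded. This is known for
small data \cite{BD} and in spherical symmetry \cite{HorstSym}. For general data,
Illner and Rein \cite{IR} and Perthame \cite{Per} proved decay of
$\|\rho(t)\|_{5/3}$, and Rein \cite{Rein} showed that the velocity support grows at
most like $t^{2/3}$. The exponent was lowered by Pallard \cite{Pal1,Pal2} and by
Yang \cite{Yang}, whose bound $t^{1/8+}$ is the best we know. These estimates allow
both the velocities and $\|\rho(t)\|_\infty$ to grow. Our first theorem rules this
out.

\begin{theorem}\label{main}
Let $d=3$ and $\kappa=1$. There is $C=C(f_0)$ such that $f(t,x,v)=0$ for all
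$t\in\R$ and $|v|\ge C$. Moreover, every characteristic $(X(t),V(t))$ starting in
$\supp f_0$ has a limiting velocity $V_+$, and for $t\ge1$,
$$
|V(t)-V_+|+\Bigl|\frac{X(t)}t-V_+\Bigr|\le Ct^{-1/900},
\qquad \|\rho(t)\|_\infty\le Ct^{-1/300}.
$$
\end{theorem}

The exponents have not been optimized. We do not obtain the rate
$\|\rho(t)\|_\infty\lesssim t^{-3}$ that holds for small data.

Our starting point is the four-particle Morawetz inequality of Colliander, Holmer,
Visan, and Zhang \cite{CHVZ} for the nonlinear Schr\"odinger equation on the line.
They obtain an \emph{a priori} spacetime bound by applying the Morawetz identity,
with a convex weight, to a product of copies of the solution. We do the same with
$N$ copies and let $N\to\infty$. The outcome is a form of Serre's compensated
integrability inequality \cite{Serre1,Serre2}, which we use for the whole solution
and also for selected sets of particles.

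The same inequality settles the large data problem in four dimensions. There the
attractive system has solutions that blow up \cite{Horst}; the blow-up threshold was
studied by Lemou, M\'ehats, and Rapha\"el \cite{LMR}. Pankavich \cite{Pank} proved
scattering for $d\ge4$ under a decay assumption on the field. To our knowledge,
global existence of classical solutions for large data without symmetry has been
open in four dimensions even for $\kappa=1$. Let $C_*$ be the best constant in
\begin{equation}\label{gn}
\iint\frac{\rho(x)\rho(y)}{|x-y|^2}\,dx\,dy
\le C_*\|f\|_1^{1/2}\|f\|_\infty^{1/2}\iint|v|^2f\,dx\,dv,
\end{equation}
where $0\le f\in C^1_c(\R^8)$.

\begin{theorem}[Global existence and scattering in $\R^4$]\label{scat}
Let $d=4$. For either sign of $\kappa$, the solution of \eqref{vp} can be continued
as long as its kinetic energy stays bounded. If $\kappa=1$, or if $\kappa=-1$ and
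\begin{equation}\label{threshold}
C_*^2\|f_0\|_1\|f_0\|_\infty<4,
\end{equation}
then the solution is global, it obeys
$$
\|\rho(t)\|_\infty\lesssim(1+|t|)^{-4},\qquad \|E(t)\|_\infty\lesssim(1+|t|)^{-3},
$$
and there exist $f_\pm\in C^1_c(\R^8)$ such that
$$
\|f(t,x+tv,v)-f_\pm(x,v)\|_{C^1_{x,v}}\to0\quad\text{as }t\to\pm\infty.
$$
\end{theorem}

The number $4$ in \eqref{threshold} is sharp. Above it, multiples of near-optimizers
of \eqref{gn} have $\mathcal H<0$, and they blow up by Horst's identity
$\partial_t^2\iint|x|^2f=4\mathcal H$.

Here is an outline of the two proofs.

Section~\ref{S:mor} bounds the $L^{1+3/d}_{t,x}$ norm of the density of any set of
particles in terms of their mass, their momentum, and the total impulse they
receive. The trajectories need not be close to straight lines. In
Section~\ref{S:scat} we sort the particles by the impulse they receive and apply the
inequality to each class. A class of small mass must be spread out, and then it
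cannot collect much impulse. This gives a gain of integrability for $\rho$, which
after three iterations bounds the velocities. Scattering follows from the
pseudoconformal symmetry.

For Theorem~\ref{main} we work on dyadic time intervals and measure velocities
relative to $x/t$. In Section~\ref{S:ac} we show that the velocity of a fast
particle is almost conserved. The main point is that slow particles cannot carry
energy along with it, however irregular their motion is. This estimate misses the
theorem by logarithms. In Section~\ref{S:boot} the Morawetz inequality shows that
fast particles have less mass, by a power of $t$, than the energy would allow, and
this closes the gap.

\section{Preliminaries}
We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on $f_0$. For matrices,
$A:B=\operatorname{tr}(AB)$. We allow $\kappa$ in \eqref{vp} to be a smooth function
of time.

A \emph{particle} is a point $z\in\supp f_0$. Its trajectory $(X,V)(t,z)$ solves
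$\dot X=V$, $\dot V=\kappa E(t,X)$. The map $z\mapsto(X,V)(t,z)$ is a
volume-preserving diffeomorphism of $\R^{2d}$ that carries $d\mu=f_0\,dz$ to
$f(t)\,dx\,dv$. Given $\chi:\R^{2d}\to[0,1]$, we let $f_\chi(t)$ be the density of
the image of $\chi\,d\mu$, and put
$$
\rho_\chi=\int f_\chi\,dv,\qquad m_\chi=\int\chi\,d\mu .
$$
If $\chi$ is the indicator of a set $A$, we write $\rho_A$. Since
$0\le f_\chi\le\|f_0\|_\infty$, splitting the velocity integral at $|v-w|=R$ and
optimizing in $R$ gives
\begin{equation}\label{kin}
\rho_\chi^{1+2/d}\le C_d\|f_0\|_\infty^{2/d}\int|v-w|^2f_\chi\,dv
\qquad\text{for all }w\in\R^d.
\end{equation}
Together with the Hardy--Littlewood--Sobolev inequality and
$\|\rho\|_{4/3}^2\le\|\rho\|_1^{1/2}\|\rho\|_{3/2}^{3/2}$, this shows that $C_*$ is
finite.

We will use the pseudoconformal transformation; compare \cite{FOPW,LMR}. For
$t,T>0$ set
\begin{equation}\label{lens}
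s=-\frac{T^2}{t},\qquad \tilde x=\frac{Tx}{t},\qquad \tilde v=\frac{tv-x}{T},
\qquad \tilde f(s,\tilde x,\tilde v)=f(t,x,v).
\end{equation}
At fixed time this change of variables preserves volume, and
$E(t,x)=(T/t)^{d-1}\tilde E(s,\tilde x)$. Differentiating along a trajectory, we find
$$
\frac{d\tilde X}{ds}=\tilde V,\qquad
\frac{d\tilde V}{ds}=\kappa\Bigl(\frac tT\Bigr)^{4-d}\tilde E(s,\tilde X).
$$
Thus $\tilde f$ solves \eqref{vp} with coupling $\kappa\,(t/T)^{4-d}$.

The next lemma collects the known large-time estimates that we need.

\begin{lemma}[\cite{IR,Per,Rein}]\label{known}
Let $d=3$, $\kappa=1$, and $\phi=|x|^{-1}*\rho$. For $t\ge1$,
$$
\iint|tv-x|^2f\,dx\,dv\lesssim t,\qquad \int\rho\phi\,dx\lesssim t^{-1},\qquad
\max_{z\in\supp f_0}|V(t,z)|\lesssim t^{2/3}.
$$
\end{lemma}

Finally, we recall some facts about optimal transport. For compactly supported
probability measures $\alpha,\beta$ on $\R^d$, let $\mathcal C(\alpha,\beta)$ be the
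maximum of $\int x\cdot y\,d\gamma$ over all $\gamma$ with marginals $\alpha$ and
$\beta$. Let $\omega$ be normalized Lebesgue measure on the unit ball $\BB$.

\begin{lemma}[\cite{Brenier,McCann,Villani}]\label{ot}
\textup{(i)} The function $\mathcal C$ is weakly continuous on pairs of measures
supported in a fixed compact set. Moreover,
$$
\mathcal C\Bigl(\frac1N\sum_i\delta_{x_i},\frac1N\sum_i\delta_{y_i}\Bigr)
=\frac1N\max_{\pi\in S_N}\sum_i x_i\cdot y_{\pi(i)} .
$$
\textup{(ii)} If $\varrho$ is a compactly supported probability density, the
maximizer for $\mathcal C(\varrho,\omega)$ is unique. It is the image of $\varrho$
under $x\mapsto(x,\nabla b(x))$ for a convex $b:\R^d\to\R$. The absolutely
continuous part of the Hessian of $b$ satisfies
$\det D^2_{ac}b=|\BB|\varrho$ almost everywhere on $\{\varrho>0\}$.
\end{lemma}

\section{A many-particle Morawetz inequality}\label{S:mor}
Interaction Morawetz inequalities were introduced for two particles in \cite{CKSTT}
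and extended to four in \cite{CHVZ}. With a fixed number $k$ of particles, a cluster
of mass $m$ is counted with the factor $m^k$. We must detect clusters of very small
mass, and letting the number of particles tend to infinity improves this factor to
$m^{1+1/d}$.

The resulting estimate is in substance due to Serre \cite{Serre1,Serre2}. He bounds
the determinant of the mass--momentum tensor by optimal transport in spacetime, and
applies this bound to \eqref{vp}. We derive the form we need by the product method
of \cite{CHVZ}. Our weight is the logarithm of a permanent; the connection between
such functions and optimal transport appears in the work of Berman \cite{Berman}.

\begin{proposition}[Interaction Morawetz estimate]\label{mor}
Let $f$ solve \eqref{vp} on a compact interval $I$, and let $\chi:\R^{2d}\to[0,1]$
be continuous. Then
\begin{equation}\label{mor1}
\int_I\int\rho_\chi^{1+3/d}\,dx\,dt\lesssim
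m_\chi^{1/d}\int\Bigl(\max_I|V|+\int_I|\dot V|\,dt\Bigr)\chi\,d\mu .
\end{equation}
If $\kappa\ge0$ on $I$, then also
\begin{equation}\label{mor2}
\int_I\int\rho^{1+3/d}\,dx\,dt\lesssim\max_{t\in I}\iint|v|f\,dx\,dv .
\end{equation}
The constants depend only on $d$, $\|f_0\|_1$, and $\|f_0\|_\infty$.
\end{proposition}

\begin{proof}
We may assume $m:=m_\chi>0$. On the open set where $\rho_\chi>0$, define the
continuous functions
$$
u=\frac1{\rho_\chi}\int vf_\chi\,dv,\qquad
\Sigma=\frac1{\rho_\chi}\int(v-u)\otimes(v-u)f_\chi\,dv .
$$
By Chebyshev's inequality, at least half of the mass of $f_\chi(t,x,\cdot)$ lies in
the ellipsoid $(v-u)\cdot\Sigma^{-1}(v-u)\le2d$. As $f_\chi$ is bounded,
\begin{equation}\label{cov}
\rho_\chi\lesssim(\det\Sigma)^{1/2}.
\end{equation}

For each $N$, choose $y_1,\dots,y_N\in\BB$ so that
$\omega_N=\frac1N\sum\delta_{y_i}$ converges weakly to $\omega$. On $(\R^d)^N$ we use
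the weight
$$
\Phi(x_1,\dots,x_N)=\frac1N\log\sum_{\pi\in S_N}
\exp\Bigl(N\sum_{i}x_i\cdot y_{\pi(i)}\Bigr).
$$
It is smooth, convex, and symmetric in its arguments. Its gradient in $x_i$ is
$\nabla_i\Phi=\sum_\pi p_\pi y_{\pi(i)}$, where the $p_\pi$ are the exponentials
above divided by their sum. In particular, $|\nabla_i\Phi|\le1$.

Let $z_1,\dots,z_N$ be independent particles with law $m^{-1}\chi\,d\mu$, and let
$(X_i,V_i)$ be their trajectories. Their joint density is the product of $N$ copies
of $f_\chi/m$. Define the Morawetz action and the averaged weight by
$$
M(t)=\frac mN\,\EE\sum_i\nabla_i\Phi(X_1,\dots,X_N)\cdot V_i,\qquad
a_N(t,x)=\EE\,\Phi(x,X_2,\dots,X_N).
$$
Then $|M(t)|\le\int|V|\chi\,d\mu$, the function $a_N(t,\cdot)$ is convex, and
$|\nabla a_N|\le1$. By symmetry,
$$
M'(t)=\frac mN\,\EE\sum_{i,j}V_i\cdot(\nabla_i\nabla_j\Phi)V_j
+\kappa\int\nabla a_N\cdot E\,\rho_\chi\,dx .
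$$
Write $V_i=u(X_i)+\xi_i$. Given the positions, the $\xi_i$ are independent, with mean
zero and covariance $\Sigma(X_i)$. The terms linear in $\xi$ therefore have
expectation zero, as do those containing both $\xi_i$ and $\xi_j$ with $i\ne j$. The
part quadratic in $u$ is nonnegative because $\Phi$ is convex. Integrating in time,
we obtain
\begin{equation}\label{morN}
\begin{split}
\int_I\int D^2a_N:\Sigma\,\rho_\chi\,dx\,dt
&\le2\max_I\int|V|\chi\,d\mu\\
&\quad-\int_I\kappa\int\nabla a_N\cdot E\,\rho_\chi\,dx\,dt .
\end{split}
\end{equation}
The last term is at most $\int\int_I|\dot V|\,dt\,\chi\,d\mu$. If $\chi=1$ and
$\kappa\ge0$ it can be discarded, since convexity gives
$$
\int\nabla a_N\cdot E\,\rho\,dx
=\frac12\iint\bigl(\nabla a_N(x)-\nabla a_N(y)\bigr)\cdot K(x-y)\rho(x)\rho(y)\,dx\,dy\ge0 .
$$
By Fatou's lemma, both claims now follow if we prove, for each fixed $t$, that
\begin{equation}\label{liminf}
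\liminf_{N\to\infty}\int D^2a_N:\Sigma\,\rho_\chi\,dx
\gtrsim m^{-1/d}\int\rho_\chi^{1+3/d}\,dx .
\end{equation}

Put $\varrho=\rho_\chi(t)/m$ and consider the probability measures
$$
\gamma_N=\frac1N\,\EE\sum_\pi p_\pi(X_1,\dots,X_N)\sum_i\delta_{(X_i,y_{\pi(i)})}.
$$
Their marginals are $\varrho$ and $\omega_N$, and every continuous vector field
$\zeta$ satisfies
\begin{equation}\label{bary}
\int\zeta(x)\cdot y\,d\gamma_N=\int\zeta\cdot\nabla a_N\,\varrho\,dx .
\end{equation}
By convexity and $\Phi(0)=\frac1N\log N!\le\log N$,
$$
\sum_i x_i\cdot\nabla_i\Phi\ge\Phi(x_1,\dots,x_N)-\Phi(0)
\ge\max_\pi\sum_i x_i\cdot y_{\pi(i)}-\log N .
$$
Hence, by Lemma~\ref{ot}(i) and the law of large numbers,
$$
\int x\cdot y\,d\gamma_N\ge
\EE\,\mathcal C\Bigl(\frac1N\sum_i\delta_{X_i},\omega_N\Bigr)-\frac{\log N}N
\longrightarrow\mathcal C(\varrho,\omega).
$$
Every weak limit point of $\gamma_N$ is therefore the maximizer described in
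Lemma~\ref{ot}(ii).

Since $\varrho$ is continuous, \eqref{bary} shows that $\nabla a_N\to\nabla b$ as
distributions on the open set $\{\varrho>0\}$. The Hessians are nonnegative matrix
measures, so they converge against continuous functions with compact support in this
set. Exhausting the set by such functions and dropping the singular part of $D^2b$,
we see that the left side of \eqref{liminf} is at least
$$
\int D^2_{ac}b:\Sigma\,\rho_\chi\,dx
\ge d\int(\det D^2_{ac}b)^{1/d}(\det\Sigma)^{1/d}\rho_\chi\,dx .
$$
Here we used the arithmetic--geometric mean inequality. Now \eqref{liminf} follows
from \eqref{cov} and $\det D^2_{ac}b=|\BB|\rho_\chi/m$.
\end{proof}

\section{Proof of Theorem~\ref{scat}}\label{S:scat}
Let $d=4$. By time reversal we need only consider $t\ge0$. Suppose that $f$ exists
on $[0,\tau_*)$, with $\tau_*<\infty$, and that its kinetic energy is bounded there.
Fix $\tau<\tau_*$. All spacetime norms are taken on $[0,\tau]\times\R^4$, so they
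are finite. Constants may depend on $\tau_*$ and on the bound for the kinetic energy,
but not on $\tau$. The impulse received by a particle is
$$
Q(z)=\int_0^\tau|E(t,X(t,z))|\,dt .
$$
It is continuous in $z$, and $|V(t,z)|\lesssim1+Q(z)$ on $\supp f_0$.

By \eqref{kin}, $\rho(t)$ is bounded in $L^1\cap L^{3/2}$. The
Hardy--Littlewood--Sobolev inequality reads
\begin{equation}\label{hls}
\|E\|_q\lesssim\|\rho\|_p,\qquad \frac1q=\frac1p-\frac14,\quad 1<p<4 .
\end{equation}
Taking $p=\frac{28}{19}<\frac32$, we get $\|E(t)\|_{7/3}\lesssim1$. Thus
\eqref{mor1} with $\chi=1$ gives
$$
\|\rho\|_{L^{7/4}_{t,x}}^{7/4}\lesssim1+\iint\rho|E|\,dx\,dt
\lesssim1+\|\rho\|_{L^{7/4}_{t,x}},
$$
and so
\begin{equation}\label{start}
\|\rho\|_{L^{7/4}_{t,x}}\lesssim1 .
\end{equation}
The next lemma upgrades this bound.

\begin{lemma}\label{gain}
Let $\frac74\le p<4$ and $\frac1q=\frac1p-\frac14$. If
$\|\rho\|_{L^p_{t,x}}\lesssim1$, then $\|\rho\|_{L^r_{t,x}}\lesssim1$ whenever
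$\frac74\le r<\frac78+\frac{15}{32}q$.
\end{lemma}

\begin{proof}
Choose a continuous partition of unity $1=\sum\chi_\lambda$, indexed by
$\lambda=1,2,4,\dots$, with $Q\le2$ on $\supp\chi_1$ and
$\lambda/2\le Q\le2\lambda$ on $\supp\chi_\lambda$ for $\lambda\ge2$. Let
$\rho_\lambda$ and $m_\lambda$ be the corresponding densities and masses. Particles
in $\supp\chi_\lambda$ have speed $O(\lambda)$, so \eqref{mor1} and the bound on $f$
give
\begin{equation}\label{three}
\|\rho_\lambda(t)\|_1=m_\lambda,\qquad \rho_\lambda\lesssim\lambda^4,\qquad
\iint\rho_\lambda^{7/4}\,dx\,dt\lesssim\lambda m_\lambda^{5/4}.
\end{equation}
Let $\theta=\frac7{3q}$. Since $p\ge\frac74$, we have $0<\theta\le\frac34$ and
$\frac{4\theta}7+\frac1p\le1$. Also $1-\frac1q=(1-\theta)+\frac{4\theta}7$. For
$\lambda\ge2$, H\"older's inequality, \eqref{hls}, and \eqref{three} yield
\begin{align*}
\lambda m_\lambda\le2\int Q\chi_\lambda\,d\mu
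&=2\iint\rho_\lambda|E|\,dx\,dt\\
&\lesssim m_\lambda^{1-\theta}\|\rho_\lambda\|_{L^{7/4}_{t,x}}^{\theta}\|E\|_{L^p_tL^q_x}
\lesssim\lambda^{4\theta/7}m_\lambda^{1-2\theta/7}.
\end{align*}
Therefore $m_\lambda\lesssim\lambda^{2-3q/2}$. Returning to \eqref{three},
$$
\iint\rho_\lambda^r\,dx\,dt\lesssim\lambda^{4r-7}\,\lambda m_\lambda^{5/4}
\lesssim\lambda^{4r-\frac72-\frac{15}8q}.
$$
The exponent is negative, so we may sum the $L^r_{t,x}$ norms in $\lambda$.
\end{proof}

Starting from \eqref{start}, we apply the lemma with
$$
(p,q,r)=\bigl(\tfrac74,\tfrac{28}9,2\bigr),\qquad
\bigl(2,4,\tfrac83\bigr),\qquad \bigl(\tfrac83,8,\tfrac92\bigr).
$$
The upper limits for $r$ are $\frac73$, $\frac{11}4$, and $\frac{37}8$, respectively.
Since $\|E\|_\infty\lesssim\|\rho\|_1+\|\rho\|_{9/2}$, we conclude that $Q\lesssim1$
uniformly in $z$ and $\tau$. The velocity support is bounded on $[0,\tau_*)$, and the
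solution can be continued.

If $\kappa=1$, conservation of energy bounds the kinetic energy. The same is true
when $\kappa=-1$ and \eqref{threshold} holds, because \eqref{gn} gives
$$
\mathcal H\ge\Bigl(\frac12-\frac{C_*}4\|f_0\|_1^{1/2}\|f_0\|_\infty^{1/2}\Bigr)
\iint|v|^2f\,dx\,dv .
$$
This proves global existence.

We turn to scattering, and apply \eqref{lens} with $T=1$. In four dimensions
$\tilde f$ solves the same system on $-1\le s<0$. Its data at $s=-1$ lie in $C^1_c$
and have the same $L^1$ and $L^\infty$ norms as $f_0$. By what we have just proved,
$\tilde f$ extends to a compactly supported $C^1$ function on $[-1,0]\times\R^8$.
Hence
$$
f(t,x+tv,v)=\tilde f\Bigl(-\frac1t,\,v+\frac xt,\,-x\Bigr)
\longrightarrow\tilde f(0,v,-x)=:f_+(x,v)
$$
in $C^1$. Moreover, $|tv-x|\lesssim1$ on the support of $f(t)$ for $t\ge1$. This
gives $\|\rho(t)\|_\infty\lesssim t^{-4}$, and then
$\|E(t)\|_\infty\lesssim\|\rho\|_1^{1/4}\|\rho\|_\infty^{3/4}\lesssim t^{-3}$.
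The proof of Theorem~\ref{scat} is complete.

\section{Almost conservation of velocity}\label{S:ac}
From now on $d=3$ and the force is repulsive. Fix a large $T$, and apply
\eqref{lens} to the solution on the time interval $[T,2T]$. We drop the tildes and
call the new time $t$. We obtain a solution of \eqref{vp} on $I=[-T,-T/2]$ whose
coupling satisfies $1\le\kappa\le2$ and $|\kappa'|\le4/T$. By Lemma~\ref{known},
\begin{equation}\label{energy}
\iint|v|^2f\,dx\,dv+\int\rho\phi\,dx\lesssim T^{-1},\qquad \phi=|x|^{-1}*\rho .
\end{equation}
Set
$$
P=1+\max_{I\times\supp f_0}|V|,\qquad L=\log T,\qquad r_0=T^{-10}.
$$
Lemma~\ref{known} also gives $P\le T$ and $|X|\le T^2$ for large $T$. All constants
below are independent of $T$ and of the particle considered.

By \eqref{kin} and \eqref{energy}, $\|\rho\|_{5/3}\lesssim T^{-3/5}$, while
$\|\rho\|_\infty\lesssim P^3$. Consequently,
\begin{align}
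\|\phi\|_\infty&\lesssim\|\rho\|_1^{1/6}\|\rho\|_{5/3}^{5/6}\lesssim T^{-1/2},\label{phi}\\
\bigl\||x|^{-2}*\rho\bigr\|_\infty&\lesssim\|\rho\|_{5/3}^{5/9}\|\rho\|_\infty^{4/9}
\lesssim T^{-1/3}P^{4/3}.\label{crude}
\end{align}
For a measurable set $G\subset I$, define
$$
\imp_G(z)=2\int_G\int\frac{\rho(t,x)}{|x-X(t,z)|^2}\,dx\,dt .
$$
This dominates $\int_G|\dot V|\,dt$. We also write
$$
G_W(z)=\{t\in I:|V(t,z)|\ge W\},\qquad B_r(t,z)=\{x:|x-X(t,z)|\le r\}.
$$

\begin{proposition}[Velocity increment]\label{ac}
There is $c>0$ such that the following holds for all large $T$ and all $W>0$, with
$$
\delta(W):=\frac{c\,TW^4}{P^2L}.
$$
For every particle $z$ and every closed interval $J\subset I$ with $|J|\le\delta(W)$,
\begin{equation}\label{HW}
\max_J|V(t,z)|\ge W\quad\Longrightarrow\quad\imp_J(z)\le W/10 .
\end{equation}
Moreover, if $T^{-2/9}\le W\le1$ and $r\ge r_0$, then
\begin{equation}\label{tube}
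\int_{G_W(z)}\int_{B_r(t,z)}\rho^{5/3}\,dx\,dt\lesssim r\,\frac{L^2P^3}{TW^6}.
\end{equation}
\end{proposition}

We prepare for the proof with three lemmas. The first converts bounds like
\eqref{tube} into bounds on the impulse.

\begin{lemma}\label{field}
Let $z$ be a particle and $G\subset I$. Suppose that $0\le\sigma(t,x)\lesssim U^3$
with $U\le T$, and that
$$
\int_G\int_{B_r(t,z)}\sigma^{5/3}\,dx\,dt\le Dr\qquad\text{for all }r\ge r_0 .
$$
Then, for $R\ge r_0$,
\begin{align}
\int_G\int_{\R^3\setminus B_R(t,z)}\frac{\sigma\,dx\,dt}{|x-X(t,z)|^2}
&\lesssim|G|^{2/5}D^{3/5}R^{-1/5},\label{far}\\
\int_G\int_{\R^3}\frac{\sigma\,dx\,dt}{|x-X(t,z)|^2}
&\lesssim(|G|DU)^{1/2}+T^{-6}.\label{all}
\end{align}
\end{lemma}

\begin{proof}
By H\"older's inequality, the shell $B_{2r}\setminus B_r$ contributes at most a
constant times $r^{-2}(|G|r^3)^{2/5}(Dr)^{3/5}$. Summing over $r=2^jR$ gives
\eqref{far}. The ball $B_R$ contributes $O(|G|U^3R)$, and \eqref{all} follows on
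choosing $R=r_0+|G|^{-1/2}D^{1/2}U^{-5/2}$.
\end{proof}

The second lemma is a two-particle Morawetz estimate. It plays the role of the time
averaging in \cite{Pf,Sch}.

\begin{lemma}\label{two}
Let $J\subset I$ be an interval, and let $A$ be a measurable set of particles on
which $\imp_J\le P$. For all $z_*\in A$ and $r>0$,
$$
\int_J\int_{B_r(t,z_*)}\rho_A^{5/3}\,dx\,dt\lesssim rP\mu(A).
$$
\end{lemma}

\begin{proof}
Let $(X_*,V_*)$ be the trajectory of $z_*$. The weight $a(x)=(r^2+|x|^2)^{1/2}$ is
convex, with $|\nabla a|\le1$ everywhere and $D^2a\ge\frac1{3r}$ for $|x|\le r$. So
for any $z\in A$,
$$
\frac d{dt}\bigl[\nabla a(X-X_*)\cdot(V-V_*)\bigr]
\ge\frac{|V-V_*|^2}{3r}\mathbf 1_{\{|X-X_*|\le r\}}-|\dot V|-|\dot V_*| .
$$
It follows that $\int_J|V-V_*|^2\mathbf 1_{\{|X-X_*|\le r\}}\,dt\lesssim rP$. Now
integrate over $A$ and use \eqref{kin} with $w=V_*(t)$.
\end{proof}

The third lemma deals with the slow particles as well. We estimate their energy flux
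through a plane that moves with a fast particle.

\begin{lemma}\label{flux}
Let $W\ge T^{-2/9}$, and assume that \eqref{HW} holds with $W/4$ in place of $W$. If
$|J|\le\delta(W/4)$ and $\max_J|V(t,z_*)|\ge W/2$, then
$$
\int_J\int_{B_r(t,z_*)}\rho^{5/3}\,dx\,dt\lesssim r\,\frac{LP}{TW^2}
\qquad\text{for all }r\ge r_0 .
$$
The implicit constant does not depend on $c$.
\end{lemma}

\begin{proof}
Note that $W\le2P$. Let $A$ be the set of particles whose speed reaches $W/4$ during
$J$, and let $S$ consist of the remaining particles. By assumption,
$\imp_J\le W/40$ on $A$. Particles in $A$ thus have speed at least $W/5$ throughout
$J$, and \eqref{energy} gives
\begin{equation}\label{massA}
\mu(A)\lesssim T^{-1}W^{-2}.
\end{equation}
Since $z_*\in A$, Lemma~\ref{two} yields the required bound for $\rho_A$.

To treat $\rho_S$, choose a time in $J$ at which $|V_*|\ge W/2$, and let $e$ be the
direction of $V_*$ at that time. For $z\in S$ and $t\in J$,
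\begin{equation}\label{overtake}
(V_*-V)\cdot e\ge\frac W2-\frac W{40}-\frac W4\ge\frac W5 .
\end{equation}
Let $\Psi(\xi)=\sgn(\xi)\log(1+|\xi|/r_0)$, so that $\Psi'(\xi)=(r_0+|\xi|)^{-1}$.
For $|\xi|,|\eta|\le2T^2$ we have
\begin{equation}\label{Psi}
|\Psi(\xi)|\lesssim L,\qquad |\Psi(\xi)-\Psi(\eta)|\lesssim L\,\Psi'(\xi)\,|\xi-\eta| .
\end{equation}
The second bound follows from the mean value theorem if
$\Psi'(\xi)|\xi-\eta|\le\frac12$, and from the first bound otherwise.

Let $\phi_S=|x|^{-1}*\rho_S$ and $E_A=K*\rho_A$. For $z\in S$, put
$$
\xi=(X_*-X)\cdot e,\qquad h=\tfrac12|V|^2+\tfrac\kappa2\phi_S(t,X),
$$
and define $H(t)=\int_S\Psi(\xi)h\,d\mu$. By \eqref{energy}, $|H|\lesssim L/T$.
Using the subscript $1$ for a second particle, we compute
$$
\dot h=\frac\kappa2\int_SK(X-X_1)\cdot(V+V_1)\,d\mu(z_1)
+\kappa V\cdot E_A(t,X)+\frac{\kappa'}2\phi_S(t,X).
$$
To justify the differentiation, replace $|x|^{-1}$ by $(\eps^2+|x|^2)^{-1/2}$ and let
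$\eps\to0$; this is permitted because $\rho_S$ is bounded and compactly supported.
Thus
$$
H'=\int_S\Psi'(\xi)\,\dot\xi\,h\,d\mu+R_1+R_2+R_3,
$$
where $R_1,R_2,R_3$ come from the three terms of $\dot h$.

Since $K$ is odd, \eqref{Psi} gives
\begin{align*}
|R_1|&=\frac\kappa2\Bigl|\int_S\int_S\bigl(\Psi(\xi)-\Psi(\xi_1)\bigr)
K(X-X_1)\cdot V\,d\mu(z_1)\,d\mu(z)\Bigr|\\
&\lesssim L\int_S\Psi'(\xi)|V|\phi_S\,d\mu
\lesssim LT^{-1/4}\int_S\Psi'(\xi)h\,d\mu .
\end{align*}
In the last step we used $|V|\phi_S^{1/2}\le h$ and \eqref{phi}. As $W\ge T^{-2/9}$
and $T$ is large, \eqref{overtake} shows that $|R_1|$ is at most half of the first
term in $H'$.

For $R_2$, we interchange the integrals over $S$ and $A$ and use \eqref{massA}:
$$
\int_J|R_2|\,dt\lesssim LW\int_A\imp_J\,d\mu\lesssim LW^2\mu(A)\lesssim L/T .
$$
Finally, $\int_J|R_3|\,dt\lesssim L/T$ by \eqref{energy}. Integrating $H'$ over $J$,
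we arrive at
$$
W\int_J\int_S\Psi'(\xi)h\,d\mu\,dt\lesssim L/T .
$$
If $r\ge r_0$ and $|X-X_*|\le r$, then $\Psi'(\xi)\ge\frac1{2r}$. Hence \eqref{kin}
gives
$$
\int_J\int_{B_r(t,z_*)}\rho_S^{5/3}\,dx\,dt\lesssim\frac{rL}{TW}
\lesssim r\,\frac{LP}{TW^2},
$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ac}]
We prove \eqref{HW} for $W\le4^kT^{-2/9}$ by induction on $k$. If $W\le T^{-2/9}$,
then \eqref{crude} and $P\ge1$ give
$$
\imp_J\lesssim\delta(W)T^{-1/3}P^{4/3}\le cW\cdot T^{2/3}W^3\le cW,
$$
which suffices when $c$ is small.

Now let $W>T^{-2/9}$ and assume the claim for $W/4$. Divide $J$ into $256$ equal
intervals $J'$, each of length at most $\delta(W/4)$. If the speed of $z$ reaches
$W/2$ during $J'$, then Lemma~\ref{flux} and \eqref{all}, with $U=P$, show that
$$
\imp_{J'}(z)\le C\Bigl(\delta(W)\frac{LP^2}{TW^2}\Bigr)^{1/2}+CT^{-6}
=C\sqrt c\,W+CT^{-6}\le\frac W{2560}.
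$$
Here $c$ is small and $T$ is large, independently of $k$. Begin with an interval on
which the speed reaches $W$, and proceed to its neighbors in both directions. At each
stage the accumulated impulse is at most $W/10$. The speed therefore stays above
$W/2$, and the estimate applies to the next interval. This proves \eqref{HW}.

To obtain \eqref{tube}, divide $I$ into $O(P^2L/W^4)$ intervals of length at most
$\delta(W/4)$, and apply Lemma~\ref{flux} to those that meet $G_W(z)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S:boot}
In the original variables, let $Z(t,z)=tV(t,z)-X(t,z)$. The theorem will follow from
the estimate
\begin{equation}\label{goal}
|Z(t,z)|\lesssim t^{1-1/900}\qquad\text{for }t\ge1,\ z\in\supp f_0 .
\end{equation}
Until \eqref{goal} is proved, $T$ is a large power of $2$, and all notation other
than $Z$ refers to the transformed solution of Section~\ref{S:ac}. Its velocities are
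$Z(t,z)/T$, with $T\le t\le2T$. The quantity $(|V|-W)_+$ changes only during $G_W$,
so for every $W>0$,
\begin{equation}\label{step}
\max_{[T,2T]}|Z(t,z)|\le|Z(T,z)|+T\bigl(W+\imp_{G_W(z)}(z)\bigr).
\end{equation}

\subsection*{Step 1. A logarithmic bound}
Let $p_T=P-1$ be the largest speed at scale $T$. If $p_T^2\ge4L/c$, then $P\le2p_T$
and $\delta(p_T)\ge T$. By \eqref{HW}, a particle that attains the speed $p_T$ then
satisfies
$$
\tfrac9{10}p_T\le|Z(T,z)|/T\le\tfrac12p_{T/2}.
$$
In all cases, $p_T\le\max\{2(L/c)^{1/2},\frac59p_{T/2}\}$. By induction,
\begin{equation}\label{log}
P\lesssim L^{1/2},\qquad \max_{[T,2T]}|Z|\lesssim TL^{1/2}.
\end{equation}
From now on, $a\lessapprox b$ means $a\lesssim L^Cb$ for some absolute constant $C$.

\subsection*{Step 2. The mass of the fast particles}
Proposition~\ref{mor} and \eqref{energy} give
\begin{equation}\label{L2}
\int_I\int\rho^2\,dx\,dt\lesssim T^{-1/2}.
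\end{equation}
Let $W=T^{-1/100}$ and $R=T^{-1}W^{-24}$. We split $\imp_{G_W(z)}(z)$ at distance $R$
from the particle. By \eqref{tube} and \eqref{far}, the distant part is
$$
\lessapprox T^{2/5}(T^{-1}W^{-6})^{3/5}R^{-1/5}=W^{6/5},
$$
and so it is at most $W/2$ for large $T$. The nearby part is at most
$$
n(z)=2\int_I\int_{B_R(t,z)}\frac{\rho(t,x)}{|x-X(t,z)|^2}\,dx\,dt .
$$
By Young's inequality and \eqref{L2}, $\int n\,d\mu\lesssim RT^{-1/2}$. The set
$\mathcal B_T=\{z:n(z)>W/2\}$ therefore has mass
$$
\mu(\mathcal B_T)\lesssim T^{-3/2}W^{-25}=T^{-5/4}.
$$
For $z\notin\mathcal B_T$, inequality \eqref{step} gives
$$
\max_{[T,2T]}|Z(t,z)|\le|Z(T,z)|+2T^{99/100}.
$$

Choose a power of two $T_0$ with $T^{49/50}\le T_0<2T^{49/50}$. Suppose that $z$ lies
in none of the sets $\mathcal B_{T_0},\mathcal B_{2T_0},\dots,\mathcal B_T$. Iterating
the last inequality and using \eqref{log} at scale $T_0$, we get
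$\max_{[T,2T]}|Z|\lesssim T^{99/100}$. The excluded particles have mass
$O(T_0^{-5/4})=O(T^{-49/40})$. Hence there is a constant $C_1$ such that
\begin{equation}\label{few}
\mu\bigl\{z:\max_I|V(t,z)|\ge U\bigr\}\lesssim T^{-6/5},\qquad U:=C_1T^{-1/100}.
\end{equation}

\subsection*{Step 3. A bound for every particle}
Now let $W=T^{-1/900}$, so that $U=C_1W^9<W$. Fix any particle $z_*$ and put
$G=G_W(z_*)$. Write $\rho=\rho^{lo}+\rho^{hi}$, where $\rho^{lo}$ is the density of
the particles whose current speed is less than $U$.

We have $\rho^{lo}\le\rho$ and $\rho^{lo}\lesssim U^3$. By \eqref{tube} and
\eqref{all}, the contribution of $\rho^{lo}$ to $\imp_G(z_*)$ is
$$
\lessapprox(T\cdot T^{-1}W^{-6}\cdot U)^{1/2}\lesssim W^{3/2}.
$$

For $\rho^{hi}$, divide $I$ into $\lessapprox U^{-4}$ intervals $J$ of length at most
$\delta(U)$. Let $A_J$ be the set of particles whose speed reaches $U$ during $J$.
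Then $\rho^{hi}\le\rho_{A_J}$ on $J$, and \eqref{HW} gives $\imp_J\le U/10$ on $A_J$.
If $J$ meets $G$, then $z_*\in A_J$. Applying Lemma~\ref{two} on these intervals and
using \eqref{few}, we find
$$
\int_G\int_{B_r(t,z_*)}(\rho^{hi})^{5/3}\,dx\,dt\lessapprox r\,U^{-4}T^{-6/5}.
$$
Since $\rho^{hi}\lesssim P^3$, estimate \eqref{all} shows that its contribution to
$\imp_G(z_*)$ is
$$
\lessapprox(T\cdot U^{-4}T^{-6/5})^{1/2}\lesssim T^{-2/25}.
$$

Both contributions are smaller than $W$ by a power of $T$. Thus $\imp_G(z_*)\le W$
for large $T$, and \eqref{step} gives
$$
\max_{[T,2T]}|Z(t,z_*)|\le|Z(T,z_*)|+2T^{1-1/900}.
$$
Summing over dyadic $T$ proves \eqref{goal}.

\subsection*{Step 4. Conclusion}
We return to the original variables. We have
$$
\frac d{dt}\frac Xt=\frac Z{t^2},\qquad V=\frac Xt+\frac Zt .
$$
By \eqref{goal}, $X/t$ converges to a limit $V_+$ at the rate $t^{-1/900}$, uniformly
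on $\supp f_0$, and so does $V$. In particular, the velocities are bounded for
$t\ge0$. By time reversal they are also bounded for $t\le0$. Finally, \eqref{goal}
says that $f(t,x,\cdot)$ is supported in a ball of radius $O(t^{-1/900})$ about
$x/t$. Since $f$ is bounded, $\|\rho(t)\|_\infty\lesssim t^{-1/300}$. This proves
Theorem~\ref{main}.

\end{document}
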